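\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thmtri}{Theorem \ref{thm:triangle}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kx}{\mathcal{X}}
\newcommand{\ky}{\mathcal{Y}}
\newcommand{\kw}{\mathcal{W}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Kt}{{\rm K3}^{[2]}}

\begin{document}

\title{On surface decompositions of hyperk\"ahler fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We prove Voisin's conjectures on surface decompositions and on triangle varieties for all projective hyperk\"ahler fourfolds of $\Kt$-type. In particular, every such fourfold is covered by Lagrangian surfaces. In Picard number one, these statements were known, by work of Voisin \cite{VTri}, for a few families with an explicit projective description. Our correspondences come from pairs of divisors in O'Grady's tenfolds, and their non-triviality is forced by the Hodge number $h^{5,1}=23$.
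\end{abstract}

\maketitle

\section{Introduction}

The Hilbert scheme $S^{[n]}$ of a K3 surface is rationally dominated by $S^n$, where its symplectic form becomes a sum of forms coming from the factors. A general projective deformation of $S^{[n]}$ has no underlying K3 surface, but one can still ask for such a decomposition up to a correspondence. Following Voisin \cite{VTri}, a projective hyperk\"ahler manifold $(X,\sigma)$ of dimension $2n$ is \emph{surface decomposable} if there are a smooth projective variety $\Gamma$, smooth projective surfaces $S_i$ with holomorphic two-forms $\eta_i$, and generically finite surjective morphisms
$$X\xleftarrow{\ \phi\ }\Gamma\xrightarrow{\ (\psi_i)\ }S_1\times\cdots\times S_n\quad\text{with}\quad \phi^\ast\sigma=\psi_1^\ast\eta_1+\cdots+\psi_n^\ast\eta_n.$$
The notion was introduced as a geometric counterpart of the Beauville--Fujiki relation and as an approach to Beauville's weak splitting conjecture.

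\begin{conj}[Voisin]\label{conj:main}
Every projective hyperk\"ahler manifold is surface decomposable.
\end{conj}

Products of curves in the $S_i$ give rise to Lagrangian subvarieties that cover $X$. So the conjecture contains the open question whether every projective hyperk\"ahler manifold has a \emph{Lagrangian covering}. Such coverings replace Lagrangian fibrations, which do not exist in Picard number one, see \cite{VLef}.

Conjecture \ref{conj:main} is verified in \cite{VTri} for most of the explicitly constructed locally complete families. In dimension four these include the Fano varieties of lines on cubic fourfolds, the double EPW sextics, and the Debarre--Voisin fourfolds. In each case the proof uses the projective geometry of the construction. There are, however, infinitely many moduli spaces of polarized fourfolds of $\Kt$-type, and infinitely many of them are of general type \cite{GHS}. To our knowledge, for the very general fourfold of large degree not even a Lagrangian covering was known.
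\smallskip

We treat all degrees at once.

\begin{thm}\label{thm:main}
Every projective hyperk\"ahler fourfold $X$ of $\Kt$-type is surface decomposable. In particular, $X$ is covered by Lagrangian surfaces.
\end{thm}

The starting point is the uniruled divisor $D\subset X$ provided by Charles, Mongardi, and Pacienza \cite{CMP}, on which $\sigma$ does come from a surface. To reach a general point of $X$ from $D$ we use a Lagrangian correspondence between several copies of $X$. This step is modelled on \cite{VTri}. What is new is the source of the correspondence. The symmetric square $X^{(2)}$ is the leaf space of a divisor in a tenfold of O'Grady type, and a second divisor in the same tenfold produces symplectic self-correspondences of $X\times X$. In Section \ref{sec:Iso} we show that they cannot all respect the product structure, for otherwise $H^{5,1}$ of the tenfold would be too large. Theorem \ref{thm:main} is deduced in Section \ref{sec:Surf}.
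\smallskip

A second conjecture in \cite{VTri} predicts that every projective hyperk\"ahler manifold has a \emph{triangle variety}. This is a subvariety $T\subset X\times X\times X$ which is Lagrangian for $\pr_1^\ast\sigma+\pr_2^\ast\sigma+\pr_3^\ast\sigma$, dominates each factor, and is generically finite onto its image under the three projections to $X\times X$. Section \ref{sec:Tri} settles this conjecture in the same generality.

\begin{thmtri}
Every projective hyperk\"ahler fourfold of $\Kt$-type has a triangle variety.
\end{thmtri}

Our arguments do not cover other deformation types, see Remark \ref{rem:limits}.

\section{Isogenies of the square}\label{sec:Iso}

We work over the complex numbers and write $q$ for the Beauville--Bogomolov form. Identities between forms on a singular variety are understood on a desingularization. A subvariety is \emph{isotropic} for a holomorphic two-form of the ambient manifold if the form vanishes on it. Any subvariety of an isotropic variety $V$ is isotropic, as it is dominated by a subvariety of a desingularization of $V$.

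\subsection{} By a \emph{symplectic pair} $(Y,\eta)$ we mean a smooth projective variety of dimension $2m$ with a holomorphic two-form such that $\eta^m\ne0$. An \emph{isogeny} between two pairs $(Y,\eta)$ and $(Y',\eta')$ is a smooth projective variety $\Gamma$ with generically finite surjective morphisms
$$Y\xleftarrow{\ p\ }\Gamma\xrightarrow{\ p'\ }Y'\quad\text{such that}\quad p^\ast\eta=p'^\ast\eta'.$$
Its \emph{branches} are the local biholomorphisms $p'\circ p^{-1}$ defined by the points of $\Gamma$ at which both maps are \'etale. A composition of branches of two isogenies is again a branch of an isogeny, obtained by desingularizing a component of the fibre product. In particular, being isogenous is an equivalence relation.

Let $(X,\sigma)$ be a projective hyperk\"ahler fourfold. We always equip $X\times X$ with the form $\sigma_1+\sigma_2$, where $\sigma_i\coloneqq\pr_i^\ast\sigma$. A self-isogeny of $X\times X$ consists of four morphisms $x,y,z,w\colon\Gamma\to X$, with $p=(x,y)$ and $p'=(z,w)$. Writing $\sigma_x\coloneqq x^\ast\sigma$, etc., we have
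\begin{equation}\label{eqn:four}
\sigma_x+\sigma_y=\sigma_z+\sigma_w.
\end{equation}
We call the self-isogeny \emph{mixing} if $\sigma_x\wedge\sigma_y\ne\sigma_z\wedge\sigma_w$. The existence of a mixing self-isogeny depends only on the birational class of $X$.

\subsection{} Let $(M,\sigma_M)$ be a projective hyperk\"ahler manifold of dimension $2n$. A prime divisor $E\subset M$ is \emph{algebraically coisotropic}, cf.\ \cite{VCois}, if there are a desingularization $\nu\colon\tilde E\to E\subset M$ and a surjective morphism $\rho\colon\tilde E\to Y$ onto a symplectic pair $(Y,\eta)$ of dimension $2n-2$ with $\nu^\ast\sigma_M=\rho^\ast\eta$. We refer to $(Y,\eta)$ as the \emph{leaf space} of $E$.

On any divisor $\sigma_M$ has generic rank $2n-2$, and its kernel defines the characteristic foliation. If the leaves are algebraic, then $E$ is algebraically coisotropic. Indeed, the general leaves are then the fibres of a rational map, the closed form $\sigma_M|_E$ descends to an open subset of the base, and the trace from a multisection extends it to a smooth projective model. Uniruled divisors are algebraically coisotropic as well, for holomorphic forms descend to the base of the maximal rationally connected fibration.

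For such a divisor we consider the Gysin map
$$j_E\coloneqq\nu_\ast\rho^\ast\colon H^{k,0}(Y)\to H^{k+1,1}(M).$$
It satisfies $j_E(1)=[E]$ and $j_E(a\wedge\eta)=j_E(a)\wedge\sigma_M$. The next lemma refines an observation used in \cite{CMP} to compare zero-cycles on two uniruled divisors.

\begin{lem}\label{lem:intersection}
Let $E,E'\subset M$ be algebraically coisotropic prime divisors, possibly equal, with leaf spaces $(Y,\eta)$ and $(Y',\eta')$. Then there are finitely many isogenies $(\Gamma_k,p_k,p'_k)$ between $Y$ and $Y'$ and integers $m_k$ such that
\begin{equation}\label{eqn:intersection}
\int_Mj_E(a)\wedge j_{E'}(b)\wedge\bar\sigma_M^{n-1}=\sum_km_k\int_{\Gamma_k}p_k^\ast a\wedge p_k'^\ast b\wedge p_k^\ast\bar\eta^{n-1}
\end{equation}
for all holomorphic forms $a$ on $Y$ and $b$ on $Y'$ whose degrees are even and add up to $2n-2$. If $q(E,E')\ne0$, then $Y$ and $Y'$ are isogenous.
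\end{lem}

\begin{proof}
The refined pull-back of the diagonal of $M$ under $\nu\times\nu'$ is represented by a cycle $\sum m_k[V_k]$ of dimension $2n-2$ supported on $\tilde E\times_M\tilde E'$, see \cite[Ch.\ 8 \& 19]{Fulton}. Let $\Gamma_k$ be a desingularization of $V_k$, with its two maps $p_k$ and $p'_k$ to $Y$ and $Y'$. Then (\ref{eqn:intersection}) is the projection formula. The forms $p_k^\ast\eta$ and $p_k'^\ast\eta'$ agree, as both are the pull-back of $\sigma_M$. If their $(n-1)$-st power vanishes, then $\Gamma_k$ does not contribute to (\ref{eqn:intersection}) and we discard it. Otherwise, $p_k$ and $p'_k$ are generically finite, i.e.\ $\Gamma_k$ is an isogeny.

By the Fujiki relation, there is a constant $c>0$ with $\int\alpha\wedge\alpha'\wedge(\sigma_M\bar\sigma_M)^{n-1}=c\cdot q(\alpha,\alpha')$ for all $\alpha,\alpha'\in H^{1,1}(M)$. Thus, for $a=\eta^{n-1}$ and $b=1$ we find
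\begin{equation}\label{eqn:volume}
c\cdot q(E,E')=\sum_km_k\int_{\Gamma_k}p_k^\ast(\eta\wedge\bar\eta)^{n-1}.
\end{equation}
In particular, the sum is not empty if $q(E,E')\ne0$.
\end{proof}

\subsection{} From now on $M$ is of OG10-type, i.e.\ a deformation of O'Grady's tenfold \cite{OG10}. We need two facts about these manifolds.

\begin{lem}\label{lem:line}
The kernel of the multiplication $\sigma_M\colon H^{5,1}(M)\to H^{7,1}(M)$ is of dimension one.
\end{lem}

\begin{proof}
By de Cataldo, Rapagnetta, and Sacc\`a \cite{dCRS}, one has $h^{3,1}(M)=22$ and $h^{5,1}(M)=23$. As $\sigma_M^2\colon\Omega_M^3\to\Omega_M^7$ is an isomorphism, the map in question is surjective and its target is of dimension $22$.
\end{proof}

\begin{remark}
Alternatively, one can use the decomposition $H^\ast(M)=V_{(5)}\oplus V_{(2,2)}$ under the Looijenga--Lunts--Verbitsky algebra, due to Green, Kim, Laza, and Robles \cite{GKLR}. The first summand contributes $\sigma_M^2\cdot H^{1,1}(M)$ to $H^{5,1}(M)$, and the second one contributes the line in Lemma \ref{lem:line}.
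\end{remark}

\begin{lem}\label{lem:second}
Assume that $M$ is projective of Picard number two and that $\Sigma\subset M$ is a prime divisor with $q(\Sigma)<0$. Then there is an algebraically coisotropic prime divisor $E\subset M$ such that $[\Sigma],[E]$ is a basis of $\NS(M)_\QQ$ and $q(\Sigma,E)\ne0$.
\end{lem}

\begin{proof}
It is enough to find an algebraically coisotropic prime divisor $E\ne\Sigma$ with $q(E)\leq0$. Indeed, distinct prime divisors satisfy $q(\Sigma,E)\geq0$, so $[E]$ is not a positive multiple of $[\Sigma]$. Also, $q(\Sigma,E)\ne0$, because $q$ is positive definite on $[\Sigma]^\perp\subset\NS(M)$. Prime divisors of negative square are uniruled \cite[Sec.\ 4]{Boucksom}, so we may assume that $\Sigma$ is the only one.

We claim that then $\NS(M)$ represents zero. The group of monodromy operators of $H^2(M,\ZZ)$ that respect the Hodge structure is generated by birational automorphisms and by the reflections in prime divisors of negative square \cite[Thm.\ 6.18]{Markman}. Hence, it preserves $\pm[\Sigma]$ and acts on $\NS(M)$ through a finite group. If the indefinite binary lattice $\NS(M)$ did not represent zero, Pell's equation would give it an isometry of infinite order. Some power of it extends to $H^2(M,\ZZ)$ by the identity on $\NS(M)^\perp$. Since the monodromy group has finite index in ${\rm O}(H^2(M,\ZZ))$, see \cite{Onorati}, a further power is a monodromy operator. This contradiction proves the claim.

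Both boundary rays of the positive cone in $\NS(M)_{\mathbb R}$ are therefore rational, and one of them is spanned by an integral class $\beta$ with $q(\beta,\Sigma)>0$. By \cite[Prop.\ 5.6]{Markman}, the class $\beta$ lies in the closure of the birational K\"ahler cone. According to Mongardi and Onorati \cite[Sec.\ 2]{MO}, such an isotropic class defines a Lagrangian fibration $f\colon M'\to\PP^5$ on a hyperk\"ahler manifold $M'$ birational to $M$. (This is the SYZ conjecture for OG10, cf.\ \cite{EM} for arbitrary deformation types.) The morphism $f$ is not smooth, as the Euler number $176904$ of $M'$ is non-zero.

Hwang and Oguiso \cite{HO} show that the critical values of $f$ then form a hypersurface, and that the characteristic foliation on each component of its preimage has algebraic leaves. Choose such a component $E'$. Its image is of dimension four, so $[E']\wedge\beta^5=0$, and the Fujiki relation gives $q(E',\beta)=0$. Thus, $[E']$ is a multiple of $\beta$. As $M$ and $M'$ are isomorphic in codimension one, the strict transform $E\subset M$ of $E'$ is algebraically coisotropic with $q(E)=0$.
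\end{proof}

Playing the two lemmas against each other leads to the key result.

\begin{prop}\label{prop:mixing}
Let $X$ be a projective hyperk\"ahler fourfold. Assume that there is a projective manifold $M$ of {\rm OG10}-type and of Picard number two with an algebraically coisotropic prime divisor $\Sigma$ such that $q(\Sigma)<0$ and the leaf space of $\Sigma$ is isogenous to $X\times X$. Then $X\times X$ has a mixing self-isogeny.
\end{prop}

\begin{proof}
Consider on $X\times X$ the holomorphic four-form
$$\tau\coloneqq\sigma_1^2-\sigma_1\sigma_2+\sigma_2^2=(\sigma_1+\sigma_2)^2-3\sigma_1\sigma_2.$$
From $\sigma_i^3=0$ one gets
\begin{equation}\label{eqn:tau}
\tau\wedge(\sigma_1+\sigma_2)=0\quad\text{and}\quad\tau^2=3\sigma_1^2\sigma_2^2=\tfrac12(\sigma_1+\sigma_2)^4.
\end{equation}
Suppose that no self-isogeny is mixing. Then all branches of all self-isogenies preserve $\tau$.

Under this assumption, $\tau$ can be transported to any pair $(Y,\eta)$ isogenous to $X\times X$. Namely, let $\varphi,\varphi'$ be branches of isogenies from $Y$ to $X\times X$ which are defined near the same point. Then $\varphi'\circ\varphi^{-1}$ is a branch of a self-isogeny and, therefore, $\varphi^\ast\tau=\varphi'^\ast\tau$. So, for any isogeny $(\Gamma,p,p')$ from $Y$ to $X\times X$, the normalized trace
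$$\tau_Y\coloneqq\frac{1}{\deg p}\,p_\ast p'^\ast\tau\in H^0(Y,\Omega_Y^4)$$
agrees with $\varphi^\ast\tau$ for every such branch $\varphi$. By (\ref{eqn:tau}), we have $\tau_Y\wedge\eta=0$ and $\tau_Y^2=\frac12\eta^4$. Composing branches, we also see that $p^\ast\tau_Y=p'^\ast\tau_{Y'}$ for every isogeny between two such pairs $Y$ and $Y'$.

Now set $E_0\coloneqq\Sigma$ and let $E_1$ be the divisor found in Lemma \ref{lem:second}. By Lemma \ref{lem:intersection}, their leaf spaces $Y_0$ and $Y_1$ are both isogenous to $X\times X$. The two classes
$$t_i\coloneqq j_{E_i}(\tau_{Y_i})\in H^{5,1}(M)$$
are annihilated by $\sigma_M$. On any isogeny between $Y_i$ and $Y_j$ one has $p^\ast\tau_{Y_i}\wedge p'^\ast\tau_{Y_j}=\frac12p^\ast\eta_i^4$. Hence, (\ref{eqn:intersection}) and (\ref{eqn:volume}) give
$$\int_Mt_i\wedge t_j\wedge\bar\sigma_M^4=\frac c2\cdot q(E_i,E_j)\quad\text{for all }i,j\in\{0,1\}.$$
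The matrix on the right is invertible, since $q$ is non-degenerate on $\NS(M)$. Thus, $t_0$ and $t_1$ are linearly independent, which contradicts Lemma \ref{lem:line}.
\end{proof}

\subsection{} It remains to construct $M$ from $X$. We do this by deforming O'Grady's singular moduli space together with its singular locus. For a closely related study of the singular strata in such families see \cite{OPR}.

\begin{prop}\label{prop:deform}
Let $S$ be a projective K3 surface of Picard number one. Then every sufficiently small deformation of $S^{[2]}$ which is projective of Picard number one satisfies the assumption of Proposition \ref{prop:mixing}.
\end{prop}

\begin{proof}
Put $X_0\coloneqq S^{[2]}$ and let $K_0$ be the moduli space of semistable sheaves on $S$ with Mukai vector $(2,0,-2)$. The following is known from \cite{OG10,LS,PR}. The singular locus of $K_0$ is the symmetric square $X_0^{(2)}$, and away from the diagonal the singularities are transversally of type $A_1$. Its blow-up $\pi_0\colon M_0\to K_0$ is of OG10-type. The pull-back $\pi_0^\ast$ identifies $H^2(K_0,\QQ)$ with a non-degenerate subspace of dimension $23$ of the $24$-dimensional space $H^2(M_0,\QQ)$.

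By Bakker and Lehn \cite[Sec.\ 4]{BL}, the base $U$ of the universal locally trivial deformation $\{K_t\}$ of $K_0$ is smooth of dimension $21$. Over it, $\pi_0$ extends to a simultaneous resolution $\pi_t\colon M_t\to K_t$, and the periods of the $M_t$ identify $U$ with an open subset of the period domain of $H^2(K_0,\QQ)$. We take $U$ to be a small ball. Then the family $\{K_t\}$ is topologically trivial, compatibly with the singular strata, as one sees by patching local lifts of vector fields.

The reduced singular loci of the $K_t$ form a locally trivial deformation $\mathcal S\to U$ of $X_0^{(2)}$. The \'etale double cover of the smooth part of $X_0^{(2)}$ extends to the smooth part of $\mathcal S$ and then to a finite normal cover $\ky\to\mathcal S$. In a local trivialization of $\mathcal S$, this cover is the product of $U$ with the restriction of $X_0\times X_0\to X_0^{(2)}$. So, $\ky\to U$ is a smooth deformation of $X_0\times X_0$ with an involution that extends the exchange of the factors. As $H^0(X_0,T_{X_0})=H^1(X_0,\mathcal O)=0$, the product family over $\Def(X_0)\times\Def(X_0)$ is the universal deformation of $X_0\times X_0$. Because of the involution, the classifying map of $\ky$ has the form $(\kappa,\kappa)$ for some $\kappa\colon U\to\Def(X_0)$. Since there are no vector fields, the involution is the exchange of the factors on every fibre. Therefore,
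$${\rm Sing}(K_t)\simeq X_t^{(2)},$$
where $X_t$ is the deformation of $X_0$ given by $\kappa(t)$.

Let $\Sigma_t\subset M_t$ be the prime divisor that dominates ${\rm Sing}(K_t)$. It is generically a $\PP^1$-bundle. Hence, $\sigma_{M_t}|_{\Sigma_t}$ descends to a non-zero two-form on a desingularization of $X_t^{(2)}$. After scaling $\sigma_{M_t}$, its pull-back to $X_t\times X_t$ is $\sigma_1+\sigma_2$.

Next, consider the restriction map
$$r\colon H^2(K_t,\QQ)\to H^2(X_t^{(2)},\QQ)\simeq H^2(X_t,\QQ).$$
It is constant in $t$, and for each $t$ it is a morphism of Hodge structures, which we have just seen to be non-zero on $H^{2,0}$. So its kernel consists of Hodge classes, and there are none for very general $t$. As source and target are both of dimension $23$, the map $r$ is bijective. It takes the period of $K_t$ to that of $X_t$. Thus, $\kappa$ is an injective holomorphic map between manifolds of the same dimension, and its image is a neighbourhood of the origin. Moreover, $r$ identifies the two period quadrics. It therefore multiplies $q$ by a scalar, which is positive because $q(\sigma,\bar\sigma)>0$ on both sides.

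Finally, let $X_t$ be projective of Picard number one. Then the Hodge classes in $H^2(K_t,\QQ)$ are spanned by a class $\alpha$ with $q(\alpha)>0$. Hence, $M_t$ has Picard number two, and it is projective by \cite{Huy}. As $\Sigma_t$ is contracted by $\pi_t$, we have $\int_{\Sigma_t}\alpha^9=0$. The Fujiki relation yields $q(\alpha,\Sigma_t)=0$, and so $q(\Sigma_t)<0$.
\end{proof}

\subsection{}\label{sec:family} Let $(X,h)$ be any primitively polarized fourfold of $\Kt$-type. An open subset of a suitable Hilbert scheme provides a smooth polarized family
$$\kx\to B$$
over a smooth connected quasi-projective variety, which has $X$ as a fibre and is locally complete at every point. We say that a primitively polarized fourfold $(X',h')$ of $\Kt$-type is \emph{good} if
\begin{enumerate}
\item[(i)] the primitive cohomology $h'^\perp\subset H^2(X',\QQ)$ has no Hodge endomorphisms other than scalars (so that $X'$ has Picard number one), and
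\item[(ii)] $X'\times X'$ has a mixing self-isogeny.
\end{enumerate}

\begin{cor}\label{cor:good}
There is a non-empty subset $B^\circ\subset B$, open in the classical topology, such that the fibre $\kx_b$ is good for very general $b\in B^\circ$.
\end{cor}

\begin{proof}
Condition (i) holds at the very general point of any locally complete family.

For (ii), let $\Lambda\coloneqq H^2(X,\ZZ)$. The ${\rm O}(\Lambda)$-orbit of $h$ is determined by $q(h)$ and by the divisibility of $h$, which is one or two, see \cite{GHS}. In the second case $q(h)\equiv6\bmod 8$. Hence, there is a projective K3 surface $S$ with ${\rm Pic}(S)=\ZZ\ell$ and an isometry $\Lambda\simeq H^2(S^{[2]},\ZZ)$ that takes $h$ to $h_0\coloneqq\ell$ or to $h_0\coloneqq2\ell-\delta$, respectively. Here, $2\delta$ is the class of the Hilbert--Chow divisor.

Consider the sufficiently small deformations of $S^{[2]}$ on which $h_0$ stays of type $(1,1)$. They are projective, and their periods fill a non-empty classical open subset $V$ of the polarized period space $\mathcal P$, i.e.\ of the quotient of the period domain of $h^\perp$ by the stabilizer of $h$ in ${\rm O}(\Lambda)$. The variety $\mathcal P$ is irreducible and the period map $B\to\mathcal P$ is a dominant morphism \cite{GHS}. So the preimage $B^\circ$ of $V$ is not empty.

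By the global Torelli theorem \cite{VerbTor}, \cite[Sec.\ 9]{Markman}, fourfolds of $\Kt$-type with Hodge isometric integral second cohomology are birational. Thus, $\kx_b$ is birational to one of the above deformations of $S^{[2]}$ for all $b\in B^\circ$. If its Picard number is one, then (ii) follows from Propositions \ref{prop:deform} and \ref{prop:mixing}.
\end{proof}

\section{Surface decompositions}\label{sec:Surf}

We first deal with good fourfolds and then specialize.

\subsection{} Let $(X,h)$ be good. By \cite{CMP}, every projective manifold of ${\rm K3}^{[n]}$-type with $n\leq7$ contains a uniruled divisor. We fix a uniruled prime divisor $D\subset X$. Its class is a positive multiple of $h$ and its leaf space is a surface. The leaves over a general curve in this surface sweep out a Lagrangian surface $Z\subset X$, which we fix as well.

Recall from \cite{OGnum} that $H^4(X,\QQ)=S^2H^2(X,\QQ)$ and that the class $q^\vee\in H^4(X,\QQ)$ dual to $q$ satisfies
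\begin{equation}\label{eqn:numbers}
\int_X\alpha^4=3\,q(\alpha)^2,\qquad\int_Xq^\vee\wedge\alpha^2=25\,q(\alpha),\qquad\int_X(q^\vee)^2=575
\end{equation}
for all $\alpha\in H^2(X)$. By (i), the Hodge classes in $H^4(X,\QQ)$ are spanned by $h^2$ and $q^\vee$. The use of the Wirtinger inequality in the following proof goes back to Verbitsky \cite{VerbTri}.

\begin{lem}\label{lem:meets}
The Lagrangian surface $Z$ meets every surface $G\subset X$.
\end{lem}

\begin{proof}
Put $e\coloneqq q(h)$ and let $\omega_I,\omega_J,\omega_K$ be the K\"ahler forms of the hyperk\"ahler metric with $[\omega_I]=h$. Then $q(\omega_J)=e$ and $q(\omega_J,h)=0$. For $\gamma=a\,h^2+b\,q^\vee$ we obtain from (\ref{eqn:numbers})
$$\int\gamma\wedge\omega_I^2=e\,(3ae+25b)\quad\text{and}\quad\int\gamma\wedge\omega_J^2=e\,(ae+25b).$$
For $\gamma=[Z]$ the first number is positive and the second one is zero. So $[Z]$ is a positive multiple of $25\,h^2-e\,q^\vee$. Again by (\ref{eqn:numbers}),
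$$\int\gamma\wedge(25\,h^2-e\,q^\vee)=50\,e\,(ae+b)=24\int\gamma\wedge\omega_I^2-22\int\gamma\wedge\omega_J^2.$$
The Wirtinger inequality gives $\int_G\omega_J^2\leq2\,{\rm vol}(G)=\int_G\omega_I^2$. Hence, $[Z]\cdot[G]>0$.
\end{proof}

\subsection{} We now cut a mixing self-isogeny with $Z$ in one variable and with $D$ in two others.

\begin{prop}\label{prop:W}
If $X$ is good, then there is an irreducible subvariety $W\subset X\times D\times D$ which dominates the first factor and is isotropic for $\sigma_1-\sigma_2-\sigma_3$.
\end{prop}

\begin{proof}
Let $x,y,z,w\colon\Gamma\to X$ be a mixing self-isogeny. At a general point of $\Gamma$, both $(x,y)$ and $(z,w)$ are \'etale and $\sigma_x\wedge\sigma_y\ne\sigma_z\wedge\sigma_w$. The tangent space at such a point has the two decompositions
$$\ker(dx)\oplus\ker(dy)=\ker(dz)\oplus\ker(dw),$$
which are both orthogonal for the symplectic form (\ref{eqn:four}). If $dz$ vanished on $\ker(dx)$, then $\ker(dx)=\ker(dz)$ and, hence, $\ker(dy)=\ker(dw)$. This would imply $\sigma_x=\sigma_z$ and $\sigma_y=\sigma_w$ at our point, which is excluded. In the same way, $dw$ does not vanish on $\ker(dx)$.

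Let $F$ be a component of a general fibre of $x\colon\Gamma\to X$. It is a smooth projective fourfold, and we claim that
\begin{equation}\label{eqn:mixed}
\int_Fy^\ast h^2\wedge z^\ast h\wedge w^\ast h>0.
\end{equation}
To see this, represent $h$ by a K\"ahler form $\omega$, so that the integrand is non-negative. At a general point of $F$, the form $y^\ast\omega$ is positive definite. Write $z^\ast\omega=i\sum u_j\wedge\bar u_j$ and $w^\ast\omega=i\sum v_k\wedge\bar v_k$ at this point. There the integrand is a positive multiple of $\sum|u_j\wedge v_k|^2$. By the above, some $u_j$ and some $v_k$ are non-zero. Together the $u_j$ and $v_k$ span the four-dimensional cotangent space of $F$, as $(z,w)$ is unramified. So not all $u_j\wedge v_k$ vanish, which proves (\ref{eqn:mixed}).

The class $z^\ast[D]\wedge w^\ast[D]$ on $F$ is represented by a two-dimensional cycle supported on $F\cap z^{-1}(D)\cap w^{-1}(D)$. By (\ref{eqn:mixed}), the image of this closed set under $y$ is of dimension at least two. According to Lemma \ref{lem:meets}, it meets $Z$. In other words,
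$$y^{-1}(Z)\cap z^{-1}(D)\cap w^{-1}(D)\subset\Gamma$$
meets the general fibre of $x$. Choose an irreducible component that dominates $X$ under $x$. On it $\sigma_y$ vanishes, since $Z$ is isotropic, and (\ref{eqn:four}) becomes $\sigma_x=\sigma_z+\sigma_w$. Let $W$ be its image under $(x,z,w)$.
\end{proof}

For the next lemma the fourfold does not have to be good.

\begin{lem}\label{lem:criterion}
Let $X$ be a projective hyperk\"ahler fourfold and let $D\subset X$ be a divisor with uniruled components. Assume that $X\times D\times D$ contains an irreducible subvariety $W$ which dominates the first factor and is isotropic for $\sigma_1-\sigma_2-\sigma_3$. Then $X$ is surface decomposable.
\end{lem}

\begin{proof}
After cutting with general hyperplanes, $W$ is generically finite over the first factor. Either $\pr_2(W)$ is of dimension at most two or it is a component of $D$. Let $S_1$ be a desingularization of $\pr_2(W)$ in the first case and its leaf space in the second. In both cases $\dim S_1\leq2$ and $\sigma_2|_W=\psi_1^\ast\eta_1$, for a dominant rational map $\psi_1\colon W\dashrightarrow S_1$ and a holomorphic two-form $\eta_1$ on $S_1$. Similarly, $\sigma_3|_W=\psi_2^\ast\eta_2$.

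Pick a desingularization $\Gamma$ of $W$ on which $\psi_1$ and $\psi_2$ are regular, and let $\phi\colon\Gamma\to X$ be the first projection. Then $\phi^\ast\sigma=\psi_1^\ast\eta_1+\psi_2^\ast\eta_2$, and so
$$2\,\psi_1^\ast\eta_1\wedge\psi_2^\ast\eta_2=\phi^\ast\sigma^2\ne0.$$
Hence, both $S_i$ are surfaces and $(\psi_1,\psi_2)$ is generically finite and surjective.
\end{proof}

\subsection{} To specialize, we use the following standard fact.

\begin{lem}\label{lem:limit}
Let $\ky\to C$ be a smooth projective morphism to a smooth curve, let $\eta$ be a section of $\Omega^2_{\ky/C}$, and let $\kw\subset\ky$ be an irreducible closed subvariety that dominates $C$. If the general fibre of $\kw\to C$ is isotropic for $\eta$, then so is every irreducible component of every fibre.
\end{lem}

\begin{proof}
By semistable reduction, there is a finite base change $C'\to C$ and a proper surjection $\kw'\to\kw$ such that $\kw'\to C'$ is flat with reduced fibres. On the locus where $\kw'\to C'$ is smooth, the pull-back of $\eta$ is a section of a vector bundle. It vanishes generically and, therefore, identically. This locus is dense in each fibre, and any component of a fibre of $\kw$ is the image of a component of a fibre of $\kw'$.
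\end{proof}

\subsection{{\it Proof of Theorem \ref{thm:main}}}\label{sec:proof}
Write $X=\kx_0$ as a fibre of the family $\kx\to B$ of Section \ref{sec:family}. By Corollary \ref{cor:good} and Proposition \ref{prop:W}, subvarieties $D$ and $W$ as above exist for the fibre over a very general point of $B^\circ$. As an abstract scheme, such a fibre is isomorphic to the geometric generic fibre, and all conditions on $D$ and $W$ are algebraic. Hence, $D$, its ruling, and $W$ spread out to flat families with the same properties over a variety $B'$ which is \'etale over $B$.

Choose a smooth pointed curve $(C,0)\to(B,0)$ together with a lift $C\setminus\{0\}\to B'$. After shrinking $C$, the family $\kx_C\to C$ carries a relative symplectic form. Let $\mathcal D$ and $\kw$ be the closures of the two families in $\kx_C$ and in its third fibre power.

Through each point of a general fibre of $\mathcal D$ passes a rational curve of bounded degree contained in this fibre. Passing to the limit, one finds that all components of the divisor $\mathcal D_0\subset X$ are uniruled. Clearly, $\kw_0\subset X\times\mathcal D_0\times\mathcal D_0$. The first projection $\kw\to\kx_C$ is proper and dominant, so some component of $\kw_0$ dominates $X$. By Lemma \ref{lem:limit}, this component is isotropic for $\sigma_1-\sigma_2-\sigma_3$. Now Lemma \ref{lem:criterion} shows that $X$ is surface decomposable.

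For the last assertion, take a point of $\Gamma$ at which $\phi$ and $\psi=(\psi_1,\psi_2)$ are \'etale, and take curves $C_i\subset S_i$ through its two images. A component of $\psi^{-1}(C_1\times C_2)$ through this point is mapped by $\phi$ onto a Lagrangian surface. These surfaces pass through the general point of $X$.\qed

\section{Triangle varieties}\label{sec:Tri}

In \cite{VTri}, triangle varieties serve to produce surface decompositions. Lemma \ref{lem:meets} allows us to argue in the opposite direction.

\begin{thm}\label{thm:triangle}
Every projective hyperk\"ahler fourfold of $\Kt$-type has a triangle variety.
\end{thm}

\subsection{} For a good fourfold, the two surfaces in the decomposition can be taken to be equal, with opposite two-forms.

\begin{prop}\label{prop:opposite}
If $X$ is good, then there is a symplectic pair $(R,\eta)$ of dimension two such that $(X,\sigma)$ is isogenous to $(R\times R,\pr_1^\ast\eta-\pr_2^\ast\eta)$.
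\end{prop}

\begin{proof}
Let $(\Gamma,\phi,\psi_1,\psi_2)$ be a surface decomposition. The general fibre of $\psi_1$ is mapped by $\phi$ onto a surface, which meets $Z$ by Lemma \ref{lem:meets}. Hence, $\phi^{-1}(Z)$ contains an irreducible surface that dominates $S_1$. Let $R$ be its desingularization and put $\eta\coloneqq\psi_1^\ast\eta_1|_R\ne0$. As $\phi^\ast\sigma$ vanishes on $R$, we have $\psi_2^\ast\eta_2|_R=-\eta$. Thus, $\psi_1\times\psi_2\colon R\times R\to S_1\times S_2$ is generically finite, and it pulls back $\pr_1^\ast\eta_1+\pr_2^\ast\eta_2$ to $\pr_1^\ast\eta-\pr_2^\ast\eta$.
\end{proof}

The conditions in the definition of a triangle variety can be checked by means of a single form. This will be important for the specialization.

\begin{lem}\label{lem:triangle}
Let $X$ be a projective hyperk\"ahler fourfold and let $T\subset X^3$ be an irreducible subvariety of dimension six. If $\sigma_1+\sigma_2+\sigma_3=0$ and $\sigma_1^2\wedge\sigma_2\ne0$ on $T$, then $T$ is a triangle variety.
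\end{lem}

\begin{proof}
For $\{i,j,k\}=\{1,2,3\}$ we have on $T$
$$\sigma_i^2\sigma_j+\sigma_i^2\sigma_k=-\sigma_i^3=0\quad\text{and}\quad3\,(\sigma_i^2\sigma_j+\sigma_i\sigma_j^2)=(\sigma_i+\sigma_j)^3=-\sigma_k^3=0.$$
So the top forms $\sigma_i^2\sigma_j$, $i\ne j$, agree up to sign, and none of them vanishes. Therefore, each $\pr_i$ is dominant and each $(\pr_i,\pr_j)$ is generically finite onto its image.
\end{proof}

\subsection{{\it Proof of Theorem \ref{thm:triangle}}}
Assume first that $X$ is good, and let $\Gamma$ be an isogeny between $X$ and $R\times R$ as in Proposition \ref{prop:opposite}. The image of the embedding
$$R^3\to(R\times R)^3,\quad(r_1,r_2,r_3)\mapsto\big((r_1,r_2),(r_2,r_3),(r_3,r_1)\big)$$
dominates each of the three factors. Its preimage in $\Gamma^3$ thus has a component which dominates it and is generically finite over it. Let $T\subset X^3$ be the image of this component. If $\theta_i$ denotes the pull-back of $\eta$ from the $i$-th factor of $R^3$, then on the component
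$$\sigma_1=\theta_1-\theta_2,\qquad\sigma_2=\theta_2-\theta_3,\qquad\sigma_3=\theta_3-\theta_1.$$
These forms add up to zero, and $\sigma_1^2\sigma_2=2\,\theta_1\theta_2\theta_3\ne0$. So $T$ is of dimension six and satisfies the assumptions of Lemma \ref{lem:triangle}.

The non-vanishing can be expressed numerically. Write the Hodge class $\pr_{2\ast}([T]\wedge\pr_1^\ast[{\rm pt}])\in H^4(X,\QQ)$ as $a\,h^2+b\,q^\vee$. By (\ref{eqn:numbers}),
\begin{equation}\label{eqn:mass}
\int_T\sigma_1^2\bar\sigma_1^2\,\sigma_2\bar\sigma_2=\big(a\,q(h)+25\,b\big)\cdot q(\sigma,\bar\sigma)\cdot\int_X\sigma^2\bar\sigma^2,
\end{equation}
and hence $a\,q(h)+25\,b\ne0$.

For arbitrary $X$, we spread out $T$ from a very general good fibre and pass to the limit along a curve, as in Section \ref{sec:proof}. This gives an effective cycle $T_0$ of dimension six on $X^3$. By Lemma \ref{lem:limit}, its components are isotropic for $\sigma_1+\sigma_2+\sigma_3$. The classes $[T]$, $h$, and $q^\vee$ are flat in the family, so (\ref{eqn:mass}) holds for $T_0$ with the same $a$ and $b$. It follows that $\sigma_1^2\wedge\sigma_2$ is non-zero on some component of $T_0$. By Lemma \ref{lem:triangle}, this component is a triangle variety.\qed

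\begin{remark}\label{rem:limits}
(i) There are two obstacles to extending the proof to manifolds of ${\rm K3}^{[n]}$-type with $n>2$. The moduli space with Mukai vector $2\cdot(1,0,1-n)$ has no symplectic resolution \cite{KLS}, and the leaf space of a uniruled divisor is no longer a surface.

(ii) Like the conjectures themselves, our results concern holomorphic forms. We do not prove any relation in ${\rm CH}_0(X)$ between the points linked by our correspondences.
\end{remark}

\end{document}
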